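\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title[A splitting theorem]{A splitting theorem for K\"ahler manifolds with nonnegative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Cheeger--Gromoll theorem on manifolds with two ends is extended to the holomorphic sectional curvature. More precisely, a complete K\"ahler manifold with nonnegative holomorphic sectional curvature and at least two ends is isometric to the product of $\mathbb R$ and a compact manifold. Nothing is assumed about the Ricci curvature, the volume growth or an upper curvature bound. When the holomorphic sectional curvature is nonnegative only outside a compact set, we bound the number of ends by a constant independent of the dimension. The proofs combine Liu's three circle argument with the fact, proved here without curvature assumptions, that two ends of infinite volume give rise to a nonconstant pluriharmonic function.
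\end{abstract}
\maketitle

\section{\bf Introduction}
One of the best known consequences of the Cheeger--Gromoll splitting theorem \cite{CG} is the following.
\begin{theorem}[Cheeger--Gromoll]\label{thm-CG}
A complete Riemannian manifold with nonnegative Ricci curvature and at least two ends is isometric to $\mathbb R\times N$ with $N$ compact.
\end{theorem}
All manifolds in this paper are connected, and ends are understood as follows.
\begin{definition}
A compact domain $K\subset M$ is the closure of a relatively compact connected open set with smooth boundary. An end with respect to $K$ is an unbounded component of $M\setminus K$. The number of ends of $M$ is the supremum over $K$ of the number of such components.
\end{definition}

On a K\"ahler manifold, write $H(v)$ for the sectional curvature of the plane spanned by $v$ and $Jv$. The condition $H\geq0$ gives no lower bound for the Ricci curvature. Still, Liu \cite{Liu} showed that it is equivalent to the three circle theorem, and he deduced sharp dimension estimates and a Liouville theorem from it. This raises the question whether theorem \ref{thm-CG} holds with $H$ in place of the Ricci curvature. The answer is yes.

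\begin{theorem}\label{thm-main}
Let $M$ be a complete K\"ahler manifold with nonnegative holomorphic sectional curvature and at least two ends. Then $M$ is isometric to $\mathbb R\times N$ with $N$ compact, and the universal cover of $M$ splits off a factor $\mathbb C$ holomorphically and isometrically.
\end{theorem}
\begin{remark}
The proof in \cite{CG} depends on the subharmonicity of Busemann functions. Under $H\geq 0$, comparison geometry controls their Hessian only on the complex line of the gradient. Our argument does not use geodesic lines. It does not decide whether a line in a manifold with one end forces a splitting.
\end{remark}

Earlier structure results for this curvature assume compactness or strict positivity. Yang \cite{Ya} proved that a compact K\"ahler manifold with $H>0$ is projective and rationally connected. The compact case with $H\geq0$ was studied by Matsumura \cite{Ma} and by Zhang and Zhang \cite{ZZ}. In the noncompact case, if $H\geq 0$, the second variation formula gives $H(\gamma')=0$ along any line $\gamma$. So $H>0$ rules out two ends, and Bi and Zhu \cite[Theorem 1.12]{BZ} recently used this observation to prove a finite-ends theorem for positive holomorphic sectional curvature. When $H$ is allowed to vanish, the observation says nothing away from the line.

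Theorem \ref{thm-main} has topological consequences parallel to those of Sormani \cite{So} and Shen and Sormani \cite{SS} for the Ricci curvature.
\begin{cor}\label{cor-top}
Let $M^n$ be a complete noncompact K\"ahler manifold of complex dimension $n$ with $H\geq0$. Suppose that the universal cover has no factor $\mathbb C$; this holds if $H>0$ at one point. Then $M$ has exactly one end $E$ with respect to any compact domain, $\pi_1(E)\to\pi_1(M)$ is surjective, and $H_{2n-1}(M;\mathbb Z)=0$.
\end{cor}

Next we allow negative curvature on a compact set. Cai \cite{Ca} and Li and Tam \cite{LT} bounded the number of ends when the Ricci curvature is nonnegative outside a ball. Their bounds depend on the dimension. The bound below does not.
\begin{theorem}\label{thm-ends}
Let $M$ be a complete K\"ahler manifold with $H\geq-1$ everywhere and $H\geq0$ outside a ball $B(p,a)$. Then $M$ has at most $1+12e^a\log(3a+9)$ ends. In particular, a complete K\"ahler manifold with $H\geq 0$ outside a compact set has finitely many ends.
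\end{theorem}

Both theorems use an existence result in which curvature plays no role.
\begin{theorem}\label{thm-ph}
A complete K\"ahler manifold with two ends of infinite volume, with respect to some compact domain, carries a nonconstant pluriharmonic function.
\end{theorem}
The study of ends through pluriharmonic functions goes back to Li \cite{Li}, Gromov \cite{Gr}, Arapura, Bressler and Ramachandran \cite{ABR}, and Napier and Ramachandran \cite{NR}. These works assume nonparabolicity, bounded geometry, pseudoconvexity or stronger curvature conditions on the ends. None of this is known in advance when $H\geq0$.

The idea we take from \cite{Liu} is to run the maximum principle on the single complex line spanned by the gradient of the distance. Applied to solutions of a Monge--Amp\`ere equation, it excludes ends of finite volume. Applied to the function of theorem \ref{thm-ph}, it gives a gradient estimate. A Bochner formula, again confined to one complex line, then shows that the gradient is parallel. For theorem \ref{thm-ends} we also follow \cite{Liu} in bounding a vanishing order by a growth rate.

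Section 2 contains the form of the three circle theorem that we need. Section 3 treats the volume of an end, and section 4 proves theorem \ref{thm-ph}. The Bochner formula is in section 5. Theorems \ref{thm-main} and \ref{thm-ends} are proved in sections 6 and 7. Section 8 collects some examples.

\section{\bf Three Circle Theorem for almost plurisubharmonic functions}
We put $\omega(v,w)=\langle Jv,w\rangle$ and $d^c\varphi=-d\varphi\circ J$. Then
$$dd^c\varphi(v,Jv)=\nabla^2\varphi(v,v)+\nabla^2\varphi(Jv,Jv),\qquad 0\leq d\varphi\wedge d^c\varphi\leq|\nabla\varphi|^2\omega .$$
For $\lambda=0$ the next lemma is Liu's three circle theorem. The proof is his, and the Hessian comparison in it is due to Li and Wang \cite{LW}.

\begin{lemma}\label{lem-3c}
Let $M$ be a complete K\"ahler manifold with $H\geq0$ on $B(q,R_0)$. Let $r=d(q,\cdot)$, $0<r_1<r_2<R_0$ and $\lambda\geq0$. Suppose $\varphi:B(q,R_0)\to[-\infty,\infty)$ is continuous, and is smooth with $\lambda\omega+dd^c\varphi\geq0$ where it is finite. Suppose
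$$F(t)=a\log t+b-\frac{\lambda t^2}{4}$$
is nondecreasing on $[r_1,r_2]$. If $\varphi\leq F(r)$ on $\{r=r_1\}\cup\{r=r_2\}$, then $\varphi\leq F(r)$ on $\{r_1\leq r\leq r_2\}$.
\end{lemma}
\begin{proof}
Let $F_\epsilon=F-\epsilon/t$. On $[r_1,r_2]$ we have $F_\epsilon'>0$ and $F_\epsilon''+F_\epsilon'/t<-\lambda$. If the lemma fails, then for small $\epsilon>0$ the maximum of $\varphi-F_\epsilon(r)$ on the closed annulus is attained at a point $x$ with $t=r(x)\in(r_1,r_2)$.

Let $\gamma$ be a unit speed minimal geodesic from $q$ to $x$, and $v=\gamma'(t)$. For small $\delta>0$, the function $\hat r=\delta+d(\gamma(\delta),\cdot)$ is smooth near $x$, and $\hat r\geq r$ with equality at $x$. So $\varphi-F_\epsilon(\hat r)$ has a local maximum at $x$. The second variation formula for the field $\frac{s-\delta}{t-\delta}J\gamma'(s)$ gives $\nabla^2\hat r(Jv,Jv)\leq 1/(t-\delta)$. Also $\nabla^2\hat r(v,v)=0$. Hence
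$$-\lambda\leq dd^c\varphi(v,Jv)\leq F_\epsilon''(t)+\frac{F_\epsilon'(t)}{t-\delta}.$$
This is impossible for small $\delta$.
\end{proof}

\begin{cor}\label{cor-grad}
Let $u$ be pluriharmonic on a complete K\"ahler manifold. If $u>0$ and $H\geq0$ on $B(x,1)$, then $|\nabla u|(x)\leq2u(x)$.
\end{cor}
\begin{proof}
The hypotheses pass to the universal cover. There $u=\mathrm{Re}\,z$ with $z$ holomorphic and $z(x)=u(x)$. On $B(x,1)$ the function $f=(z-u(x))/(z+u(x))$ is holomorphic, $|f|<1$ and $f(x)=0$. Let $r=d(x,\cdot)$ and $a,r_2\in(0,1)$. The inequality $\log|f|\leq a\log(r/r_2)$ holds for $r=r_2$ and for all small $r$. By lemma \ref{lem-3c} it holds for $r\leq r_2$. Letting $a,r_2\to1$ gives $|f|\leq r$. Now differentiate at $x$ in the direction of $\nabla u$.
\end{proof}

\section{\bf The volume of an end}
\begin{prop}\label{prop-vol}
Let $E$ be an end of a complete K\"ahler manifold $M^n$ with respect to $K$. If $H\geq0$ on $E$, then $E$ has infinite volume.
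\end{prop}
\begin{remark}
For the Ricci curvature, infinite volume is due to Calabi and Yau; see \cite{Yau}. On compact manifolds, Datar and Seshadri \cite{DS} related $H$ to the volume by counting sections. We use Monge--Amp\`ere mass in place of sections, in the spirit of Demailly \cite{De}, through the penalized equation of Berman \cite{Be}. The conformal cutoff is borrowed from Hochard \cite{Ho} and Lee and Tam \cite{LeT}.
\end{remark}
We need the following form of \cite[Theorem 1.1]{GL}.
\begin{theorem}[Guan--Li]\label{thm-GL}
Let $(\overline\Omega,\beta)$ be a compact Hermitian manifold of dimension $n\geq2$ with nonempty smooth boundary. Let $\Psi>0$ be smooth on $\overline\Omega\times\mathbb R$. Suppose $\underline\varphi\in C^\infty(\overline\Omega)$ satisfies $\beta+dd^c\underline\varphi>0$ and $(\beta+dd^c\underline\varphi)^n\geq\Psi(x,\underline\varphi)\beta^n$. Then there is $\varphi\in C^\infty(\overline\Omega)$ with
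$$\beta+dd^c\varphi>0,\qquad(\beta+dd^c\varphi)^n=\Psi(x,\varphi)\beta^n,\qquad\varphi=\underline\varphi\ \text{ on }\partial\Omega .$$
\end{theorem}

\begin{proof}[Proof of proposition \ref{prop-vol}]
After taking the product with $\mathbb P^1$, we may assume $n\geq2$. Let $R\geq6$ and choose $q\in E$ with $d(q,K)=R+1$. Then $B(q,R+1)\subset E$. We will show
\begin{equation}\label{eq-goal}
\Vol B(q,R/2)\geq c>0
\end{equation}
with $c$ independent of $R$. These balls leave every compact set as $R\to\infty$, so the proposition follows.

Put $A=2R^2$. Take a smooth function $\psi$ supported in $B(q,R/3)$, with $-A\leq\psi\leq0$ and $\psi=-A$ on $\overline B(q,R/4)$. By completeness there is $\eta\in C_c^\infty(M)$ with
$$0\leq\eta\leq1,\qquad \eta=1\text{ on }B(q,R+1),\qquad|\nabla\eta|\leq\frac1{4n\sqrt A}.$$
On $\{\eta>0\}$ consider the Hermitian metric $\beta=\eta^{-2}\omega$. It satisfies
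\begin{equation}\label{eq-theta}
d\beta=\theta\wedge\beta,\qquad\theta=-2\,d\log\eta,\qquad|\theta|_\beta=2|\nabla\eta|\leq\frac1{2n\sqrt A}.
\end{equation}
Choose $\delta>0$ with $\delta\,dd^c\eta\leq\omega/2$. Then choose a regular value $\eta_0>0$ of $\eta$ with $\delta\log(1/\eta_0)\geq A$. Let $\Omega$ be the component of $\{\eta>\eta_0\}$ containing $q$, and let
$$\underline\varphi=-1-\delta\log(\eta/\eta_0).$$
On $\overline\Omega$ we have $\underline\varphi\leq\psi-1$ and $dd^c\underline\varphi\geq-\delta\eta^{-1}dd^c\eta\geq-\beta/2$. Fix $k\geq n$ so large that $(\beta+dd^c\psi)^n\leq e^k\beta^n$. Since $2^{-n}\geq e^{-k}$, theorem \ref{thm-GL} gives a smooth solution of
\begin{equation}\label{eq-MA}
\beta_\varphi:=\beta+dd^c\varphi>0,\qquad\beta_\varphi^n=e^{k(\varphi-\psi)}\beta^n,\qquad\varphi|_{\partial\Omega}=-1 .
\end{equation}
At an interior maximum of $\varphi$ the equation gives $\varphi\leq\psi$. At an interior minimum it gives $\varphi\geq\psi$. At an interior maximum of $\varphi-\psi$ we have $0<\beta_\varphi\leq\beta+dd^c\psi$, so $\varphi-\psi\leq1$ there. Thus on $\Omega$,
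\begin{equation}\label{eq-bounds}
-A\leq\varphi\leq0,\qquad\varphi\leq\psi+1 .
\end{equation}

\begin{claim}\label{cl-1}
$\varphi\leq-3$ on $B(q,R-1)$.
\end{claim}
\begin{proof}
On $\overline B(q,R/4)$ we have $\varphi\leq1-A\leq-3$. Let $F(t)=R^2\log(t/R)+(R^2-t^2)/4$. Then $F(R)=0$, $F(R/4)\geq-R^2\log4\geq1-A$, and $F'\geq R/2$ on $[R/4,R]$. Since $\beta=\omega$ on $B(q,R+1)$, lemma \ref{lem-3c} applies with $\lambda=1$. It gives $\varphi\leq F(R-1)\leq-R/2\leq-3$ where $R/4\leq d(q,\cdot)\leq R-1$.
\end{proof}

The next two claims do not involve curvature. They are versions of the Hermitian comparison principle (compare \cite{KN}) and of the Chern--Levine--Nirenberg inequality in which only one derivative falls on the metric or the cutoff. For $0\leq j\leq n-1$ put $T_j=\beta_\varphi^j\wedge\beta^{n-1-j}$. The pairing $df\wedge d^cg\wedge T_j$ is pointwise symmetric and nonnegative, so it obeys the Cauchy--Schwarz inequality.

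\begin{claim}\label{cl-2}
$\displaystyle\int_{\{\varphi\leq-3\}}\beta^n\leq2^{n+1}e\int_{B(q,R/3)}\beta_\varphi^n$.
\end{claim}
\begin{proof}
Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-3]$ and to $0$ on $[-2,\infty)$. Put $G(t)=e^{-t/A}\vartheta(t)$. Then $-G'\geq G/A$. Moreover $G(\varphi)\leq e$, and $G(\varphi)$ has compact support in $\Omega$. Define
$$a_j=\int G(\varphi)\,\beta_\varphi^j\wedge\beta^{n-j},\qquad b_j=\frac1A\int G(\varphi)\,d\varphi\wedge d^c\varphi\wedge T_j .$$
Since $d\beta_\varphi=d\beta=\theta\wedge\beta$, we have $dT_j=\theta\wedge(jT_{j-1}+(n-1-j)T_j)$. Terms with the factor $j$ are absent when $j=0$. Stokes' theorem and (\ref{eq-theta}) give
\begin{align*}
a_{j+1}-a_j&=-\int G'(\varphi)\,d\varphi\wedge d^c\varphi\wedge T_j+\int G(\varphi)\,d^c\varphi\wedge dT_j\\
&\geq b_j-\frac1{2n}\Big(j\sqrt{a_{j-1}b_{j-1}}+(n-1-j)\sqrt{a_jb_j}\Big).
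\end{align*}
It follows by induction that $a_{j+1}\geq\frac12(a_j+b_j)$. Indeed, the previous step gives $\sqrt{a_{j-1}b_{j-1}}\leq a_j$, so the expression in parentheses is at most $n(a_j+b_j)$. In particular $a_0\leq2^na_n$.

Outside $B(q,R/3)$ we have $\psi=0$, so $\beta_\varphi^n\leq e^{-2k}\beta^n$ wherever $G(\varphi)\neq0$. Therefore
$$a_0\leq2^ne^{-2k}a_0+2^ne\int_{B(q,R/3)}\beta_\varphi^n .$$
The claim follows because $2^ne^{-2k}\leq\frac12$ and $G(\varphi)\geq1$ on $\{\varphi\leq-3\}$.
\end{proof}

\begin{claim}\label{cl-3}
$\displaystyle\int_{B(q,R/3)}\beta_\varphi^n\leq e(1+98n^2)^n\int_{B(q,R/2)}\omega^n$.
\end{claim}
\begin{proof}
Take a smooth $\zeta$ supported in $B=B(q,R/2)$, with $0\leq\zeta\leq1$, $\zeta=1$ on $B(q,R/3)$ and $|\nabla\zeta|\leq7/R$. On $B$ we have $\beta=\omega$, so $T_j$ is closed. Let
$$c_j=\int_B\zeta^{2j}e^{\varphi/A}\beta_\varphi^j\wedge\omega^{n-j}.$$
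Integrating by parts and completing the square, we get
\begin{align*}
c_{j+1}-c_j&\leq\int_B\zeta^{2j+2}e^{\varphi/A}\,dd^c\varphi\wedge T_j\\
&=-\int_Be^{\varphi/A}\Big(\frac{\zeta^{2j+2}}A\,d\varphi+2(j+1)\zeta^{2j+1}d\zeta\Big)\wedge d^c\varphi\wedge T_j\\
&\leq(j+1)^2A\int_B\zeta^{2j}e^{\varphi/A}\,d\zeta\wedge d^c\zeta\wedge T_j\ \leq\ 98n^2c_j .
\end{align*}
Hence $c_n\leq(1+98n^2)^nc_0$. Finally $e^{-1}\leq e^{\varphi/A}\leq1$ by (\ref{eq-bounds}).
\end{proof}

Let $y$ be the point with $d(y,K)=3$ on a minimal geodesic from $q$ to $K$. Then $B(y,1)\subset B(q,R-1)$. The three claims give $\Vol B(y,1)\leq C(n)\Vol B(q,R/2)$. As $y$ lies in a compact set independent of $R$, this proves (\ref{eq-goal}).
\end{proof}

\section{\bf Pluriharmonic functions on K\"ahler manifolds with two ends}
Let $K$ be a compact domain. For each component $E$ of $M\setminus K$, fix a smooth function $v_E$ on $M$ equal to $1$ on $E$ and to $0$ on the other components. Define the flux
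$$\Phi_E(u)=\int_K\langle\nabla u,\nabla v_E\rangle .$$
We restate theorem \ref{thm-ph} with the estimates needed later.

\begin{theorem}\label{thm-ph2}
Let $M$ be a complete K\"ahler manifold, and let $E_+\neq E_-$ be ends of infinite volume with respect to $K$. There is a pluriharmonic function $u$ on $M$ such that
\begin{itemize}
\item[(i)] $u\leq\max_Ku$ on $M\setminus E_+$, and $u\geq\min_Ku$ on $M\setminus E_-$;
\item[(ii)] $\int_{\{|u|<T\}}|\nabla u|^2\leq2T$ for all $T>0$;
\item[(iii)] $\Phi_{E_\pm}(u)=\pm1$, and $\Phi_E(u)=0$ for all other $E$.
\end{itemize}
\end{theorem}
\begin{remark}
The integration by parts in \cite{Li}, \cite{Gr} shows that a harmonic function is pluriharmonic if its energy on $B(p,R)$ is $o(R^2)$. We have no such bound. We apply the same computation to approximate solutions, whose sources are spread over sets of large volume.
\end{remark}
\begin{proof}
Since $E_\pm$ have infinite volume, there are nonnegative $h_j^\pm\in C_c^\infty(E_\pm)$ with $\int h_j^\pm=1$ and $\sup h_j^\pm\to0$, whose supports leave every compact set. Put $h_j=h_j^+-h_j^-$. Then
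\begin{equation}\label{eq-h}
\int h_j=0,\qquad\int h_j^2\to0 .
\end{equation}
Write $h_j=-\dv Z_j$ with $Z_j$ smooth and compactly supported. Let $\mathcal D$ be the space of $v\in W^{1,2}_{loc}(M)$ with $\nabla v\in L^2$. By the local Poincar\'e inequality, $\nabla\mathcal D$ is closed in $L^2$. Let $\nabla u_j$ be the orthogonal projection of $Z_j$ onto it. Then
\begin{equation}\label{eq-weak}
\int\langle\nabla u_j,\nabla v\rangle=\int h_jv\qquad\text{for all }v\in\mathcal D .
\end{equation}
In particular $u_j$ is smooth and $\Delta u_j=-h_j$. Normalize $\min_Ku_j=0$, and put $m_j=\max_Ku_j$.

We first check (i)--(iii) for $u_j$. Taking $v=v_E$ in (\ref{eq-weak}) gives (iii), and hence $m_j>0$. Next take $v=(u_j-m_j)^+$ on $M\setminus E_+$ and $v=0$ on $E_+$. Then $\int|\nabla v|^2=-\int h_j^-v\leq0$, so $v=0$. This is the first half of (i), and the second half is symmetric. Finally, $v=\max(s,\min(u_j,t))$ gives
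\begin{equation}\label{eq-energy}
\int_{\{s\leq u_j\leq t\}}|\nabla u_j|^2\leq t-s\qquad(s<t).
\end{equation}

The open sets $M\setminus\overline{E_-}$ and $M\setminus\overline{E_+}$ are connected, contain the interior of $K$, and cover $M$. By (i), $u_j/m_j\geq0$ on the first and $1-u_j/m_j\geq0$ on the second. These functions are bounded by $1$ on $K$, and they are harmonic on any given compact set for large $j$. By the Harnack inequality, a subsequence of $u_j/m_j$ converges smoothly on compact sets. The limit has oscillation $1$ on $K$, so it has positive energy there. But (\ref{eq-energy}) gives $\int_K|\nabla(u_j/m_j)|^2\leq1/m_j$. Thus $m_j$ is bounded along the subsequence, and we may assume that $u_j\to u$ smoothly on compact sets. Properties (i) and (iii) pass to the limit, and (ii) follows from (\ref{eq-energy}) and Fatou's lemma.

It remains to show $dd^cu=0$. For $n=1$ this holds because $u$ is harmonic. For $n\geq2$, let $|dd^cu_j|^2$ be the sum of the squares of the eigenvalues of $dd^cu_j$ with respect to $\omega$. Then
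$$n(n-1)(dd^cu_j)^2\wedge\omega^{n-2}=\big(h_j^2-|dd^cu_j|^2\big)\omega^n .$$
For a compactly supported cutoff $0\leq\chi\leq1$, Stokes' theorem gives
$$\int\chi^2(dd^cu_j)^2\wedge\omega^{n-2}=-2\int\chi\,d\chi\wedge d^cu_j\wedge dd^cu_j\wedge\omega^{n-2}.$$
Combining the two identities with the Cauchy--Schwarz inequality,
$$\int\chi^2|dd^cu_j|^2\leq2\int h_j^2+C(n)\int|\nabla\chi|^2|\nabla u_j|^2 .$$
By completeness we can let $\chi\to1$ with $\sup|\nabla\chi|\to0$. As $\nabla u_j\in L^2$, we obtain $\int|dd^cu_j|^2\leq2\int h_j^2$. This tends to $0$ by (\ref{eq-h}).
\end{proof}

\begin{cor}\label{cor-u}
Let $M$ be a complete K\"ahler manifold with $H\geq0$ outside a compact domain $K$. For any two ends $E_+\neq E_-$ with respect to $K$, there is a pluriharmonic function $u$ satisfying {\rm(i)--(iii)} and, for some constant $C$,
\begin{itemize}
\item[(iv)] $|\nabla u|\leq C(1+|u|)$ on $M$.
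\end{itemize}
\end{cor}
\begin{proof}
By proposition \ref{prop-vol}, theorem \ref{thm-ph2} applies. Let $m=1+\max_K|u|$. If $d(x,K)\geq1$, then $B(x,1)$ lies in one component of $M\setminus K$. By (i), one of $m+u$, $m-u$ is positive on it. Corollary \ref{cor-grad} gives $|\nabla u|(x)\leq2(m+|u(x)|)$. The remaining points lie in a compact set.
\end{proof}

\section{\bf A Liouville type theorem for the gradient}
The usual Bochner formula brings in the Ricci curvature. If we differentiate only along the complex line of the gradient, we get $H$ instead. Related integral formulae for holomorphic forms on compact manifolds appear in \cite{ZZ}.

\begin{lemma}\label{lem-B}
Let $u$ be pluriharmonic on a K\"ahler manifold. On $\{\nabla u\neq0\}$ put $w=\log|\nabla u|$. Let $\Pi$ be the orthogonal projection onto the span of $\nabla u$ and $J\nabla u$, and $\Pi^\perp=I-\Pi$. Then
\begin{equation}\label{eq-B}
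\dv(\Pi\nabla w)=H(\nabla u)+4|\Pi^\perp\nabla w|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $X=\nabla u$, $Y=JX$, $f=|X|^2$, and let $S=\nabla X$ be the Hessian. Pluriharmonicity means $SJ=-JS$. Hence $\dv X=\dv Y=0$, and
$$\nabla f=2SX,\qquad\nabla_XX=\nabla_YY=SX,\qquad\nabla_YX=SY=-JSX .$$
Differentiating $Xf=2\langle SX,X\rangle$ and $Yf=2\langle SX,Y\rangle$ once more, we find
$$XXf=2\langle(\nabla_XS)X,X\rangle+4|SX|^2,\qquad YYf=2\langle(\nabla_YS)X,Y\rangle+4|SX|^2 .$$
The endomorphism $\nabla_XS$ also anticommutes with $J$. So the Ricci identity gives
$$\langle(\nabla_YS)X,Y\rangle=\langle(\nabla_XS)Y,Y\rangle+\langle R(Y,X)X,Y\rangle=-\langle(\nabla_XS)X,X\rangle+H(X)f^2 .$$
Therefore $XXf+YYf=2H(X)f^2+2|\nabla f|^2$. Since $\Pi\nabla w=\frac1{2f^2}\big((Xf)X+(Yf)Y\big)$,
$$\dv(\Pi\nabla w)=\frac{XXf+YYf}{2f^2}-\frac{(Xf)^2+(Yf)^2}{f^3}=H(X)+\frac{|\nabla f|^2-|\Pi\nabla f|^2}{f^2}.$$
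This is (\ref{eq-B}).
\end{proof}

\begin{prop}\label{prop-L}
Let $u_1,\dots,u_m$ be pluriharmonic functions on a complete K\"ahler manifold, each satisfying {\rm(ii)} and {\rm(iv)}. Let $u$ be a real linear combination of them, and let $c\in\mathbb R$. If $H\geq0$ on $\{|\nabla u|>e^c\}$, then $v=(\log|\nabla u|-c)^+$ is constant.
\end{prop}
\begin{proof}
The function $v$ is locally Lipschitz and is supported in $\{|\nabla u|\geq e^c\}$, where (\ref{eq-B}) holds. Let $\chi$ be Lipschitz with compact support. Multiply (\ref{eq-B}) by $\chi^2v$ and integrate by parts:
$$\int\chi^2\big(|\Pi\nabla v|^2+4v|\Pi^\perp\nabla v|^2\big)\leq-2\int\chi v\langle\nabla\chi,\Pi\nabla v\rangle .$$
It follows that
\begin{equation}\label{eq-cacc}
\int\chi^2\big(|\Pi\nabla v|^2+8v|\Pi^\perp\nabla v|^2\big)\leq4\int v^2|\nabla\chi|^2 .
\end{equation}

Let $U=\sum|u_i|$ and $T\geq2$. Below, $C$ is independent of $T$ and $R$. By (iv), $v\leq C\log T$ on $\{U<2T\}$. By (ii),
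$$\int_{\{U<2T\}}\big(|\nabla U|^2+|\nabla u|^2\big)\leq CT .$$
Since $|\nabla u|>e^c$ where $v>0$, the set $\{v>0\}\cap\{U<2T\}$ has volume at most $CT$. Fix $p\in M$ and take
$$\chi=\tau(U/T)\,\tau(d(p,\cdot)/R),\qquad\tau(t)=\min\big(1,(2-t)^+\big).$$
The right side of (\ref{eq-cacc}) is then at most $C(\log T)^2(T^{-1}+TR^{-2})$. Let $R\to\infty$ and then $T\to\infty$. We conclude that $\nabla v=0$ on $\{v>0\}$. Hence $\nabla v=0$ almost everywhere, and $v$ is constant.
\end{proof}

\section{\bf The splitting theorem}
\begin{proof}[Proof of theorem \ref{thm-main}]
Choose two ends with respect to a compact domain, and let $u$ be the function of corollary \ref{cor-u}. It is not constant, by (iii). Proposition \ref{prop-L} applies for every $c$, so $|\nabla u|$ is a positive constant. Then (\ref{eq-B}) gives $H(\nabla u)=0$ everywhere.

At a given point, let $e_1,\dots,e_n$ be a unitary frame with $e_1$ proportional to the $(1,0)$ part of $\nabla u$. For $\xi=e_1+te^{\sqrt{-1}\theta}e_j$ with $j\geq2$, average the inequality $R(\xi,\overline\xi,\xi,\overline\xi)\geq0$ over $\theta$. This gives
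$$R_{1\overline11\overline1}+4t^2R_{1\overline1j\overline j}+t^4R_{j\overline jj\overline j}\geq0 .$$
Since $R_{1\overline11\overline1}=0$, letting $t\to0$ gives $R_{1\overline1j\overline j}\geq0$. Thus $\Ric(\nabla u,\nabla u)\geq0$. The ordinary Bochner formula
$$0=\tfrac12\Delta|\nabla u|^2=|\nabla^2u|^2+\Ric(\nabla u,\nabla u)$$
now shows that $\nabla u$ is parallel.

The flow of $\nabla u/|\nabla u|$ identifies $M$ isometrically with $\mathbb R\times N$, where $N=u^{-1}(0)$. If $N$ were noncompact, this product would have one end. So $N$ is compact. The fields $\nabla u$ and $J\nabla u$ are both parallel, so the de Rham theorem splits a factor $\mathbb C$ from the universal cover.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor-top}]
By theorem \ref{thm-main}, every covering space of $M$ has exactly one end. Let $E$ be the end of $M$ with respect to $K$, and let $M'\to M$ be the covering corresponding to the image of $\pi_1(E)$. Then $\overline E$ lifts homeomorphically to a closed unbounded domain $\overline{E'}\subset M'$ with compact boundary. If the covering had more than one sheet, $M'\setminus\overline{E'}$ would contain a preimage of each point of $E$, so it would also be unbounded. Then $M'$ would have two ends. Hence $\pi_1(E)\to\pi_1(M)$ is onto.

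Now add to $K$ the bounded components of its complement, so that $M\setminus K=E$. With integer coefficients, $H^0(M)\to H^0(E)$ is onto and $H^1(M)\to H^1(E)$ is injective. So $H^1(M,M\setminus K)=0$. Such domains $K$ exhaust $M$, and therefore $H_{2n-1}(M)\cong H^1_c(M)=0$.
\end{proof}

\section{\bf Holomorphic sectional curvature nonnegative outside a compact set}
We use the monotonicity formula of \cite{Liu} for a negative lower bound.
\begin{theorem}[Liu]\label{thm-Liu}
Let $f$ be holomorphic on a complete noncompact K\"ahler manifold with $H\geq-1$, and suppose $f$ vanishes at $q$ to order at least $\nu$. Then $\big(\sup_{B(q,r)}|f|\big)/\tanh^\nu(r/2)$ is nondecreasing in $r$.
\end{theorem}

\begin{proof}[Proof of theorem \ref{thm-ends}]
Let $K\supset\overline B(p,a)$ be a compact domain with ends $E_1,\dots,E_k$, $k\geq2$. For $i<k$ let $u_i$ be the function of corollary \ref{cor-u} for the pair $(E_i,E_k)$. By (iii), $\Phi_{E_j}(u_i)=\delta_{ij}$ for $j<k$. So the real span $V$ of the $u_i$ has dimension $k-1$ and contains no nonzero constant.

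Let $u\in V$. If $e^c>\max_{\overline B(p,a)}|\nabla u|$, then proposition \ref{prop-L} applies, and the constant $v$ must be $0$. Hence
\begin{equation}\label{eq-max}
\sup_M|\nabla u|=\max_{\overline B(p,a)}|\nabla u| .
\end{equation}

\begin{claim}\label{cl-4}
$\partial u_1\wedge\partial u_j=0$ for all $j$.
\end{claim}
\begin{proof}
This is a version of the cup product lemma of \cite{ABR}, \cite{NR}. We may assume $n\geq2$. Consider
$$\alpha=\frac{\tanh u_1}{\cosh^2u_j}\,d^cu_1\wedge du_j\wedge d^cu_j\wedge\omega^{n-2}.$$
By (\ref{eq-max}) and (ii), $|\alpha|$ is integrable. Moreover
$$d\alpha=\frac{du_1\wedge d^cu_1\wedge du_j\wedge d^cu_j\wedge\omega^{n-2}}{\cosh^2u_1\cosh^2u_j}$$
is a positive function times $|\partial u_1\wedge\partial u_j|^2\omega^n$. For cutoffs $\chi\to1$ with $\sup|\nabla\chi|\to0$ we have $\int\chi\,d\alpha=-\int d\chi\wedge\alpha\to0$. So $d\alpha=0$.
\end{proof}

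The holomorphic form $\partial u_1$ is not identically zero, so it is nonzero at some $q\in B(p,1)$. Lift $q$ to a point $\tilde q$ of the universal cover. For $u\in V$, let $z_u$ be the holomorphic function on the cover with $\mathrm{Re}\,z_u=u-u(q)$ and $z_u(\tilde q)=0$. By claim \ref{cl-4}, each $z_u$ is a power series in the single variable $z_{u_1}$ near $\tilde q$. Vanishing to order $\nu$ at $\tilde q$ therefore imposes at most $2(\nu-1)$ real linear conditions on $u$. Take $\nu=\lceil(k-1)/2\rceil$. Then $2(\nu-1)<k-1$, so there is a nonzero $u\in V$ such that $z=z_u$ vanishes to order at least $\nu$.

Normalize $\sup|\nabla u|=1$ and put $M_z(r)=\sup_{B(\tilde q,r)}|z|$. The map $z$ is $1$-Lipschitz, so $M_z(r)\leq r$. By (\ref{eq-max}), there is $x\in B(\tilde q,a+1)$ with $|\nabla u|(x)=1$. Theorem \ref{thm-Liu} for $z-z(x)$ at $x$, with the radii $r\to0$ and $r=1$, gives
$$\sup_{B(x,1)}|z-z(x)|\geq2\tanh\tfrac12 .$$
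Hence $M_z(a+2)\geq\tanh\frac12>\frac13$. Now theorem \ref{thm-Liu} at $\tilde q$ gives
$$\nu\int_{a+2}^{a+3}\frac{dr}{\sinh r}\leq\log\frac{M_z(a+3)}{M_z(a+2)}\leq\log(3a+9).$$
The integral is at least $2(e^{-2}-e^{-3})e^{-a}>e^{-a}/6$. Therefore
$$k\leq1+2\nu\leq1+12e^a\log(3a+9).$$
The last statement of the theorem follows by rescaling the metric.
\end{proof}

\section{\bf Examples}
We first note that theorem \ref{thm-main} is not contained in theorem \ref{thm-CG}. By Hitchin \cite{Hi}, every Hirzebruch surface $\mathbb F_m$ has a K\"ahler metric with $H>0$. Thus $(\mathbb C/\mathbb Z)\times\mathbb F_m$ has $H\geq0$ and two ends. Its first Chern class has degree $2-m$ on the negative section of $\mathbb F_m$. So for $m\geq3$ it carries no K\"ahler metric with nonnegative Ricci curvature. The same argument was used for $\mathbb F_m\times\mathbb C^l$ in \cite{Liu}.

The holomorphic splitting need not descend to $M$. Let $\Gamma\subset\mathbb C^2$ be generated by $(1,0)$, $(0,1)$ and $\sqrt{-1}\,(1,\sqrt2)$. The flat manifold $\mathbb C^2/\Gamma$ has two ends. A Fourier expansion shows that all its holomorphic functions are constant, so it does not fiber holomorphically over a cylinder.

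Finally, $H\geq0$ implies nonnegative scalar curvature, but that weaker condition is not enough for either theorem. The product of a complete hyperbolic Riemann surface with a small round $\mathbb P^1$ has positive scalar curvature, and it can have infinitely many ends.

\begin{thebibliography}{99}
\bibitem{ABR} D. Arapura, P. Bressler and M. Ramachandran, \emph{On the fundamental group of a compact K\"ahler manifold}, Duke Math. J. 68 (1992).
\bibitem{Be} R. Berman, \emph{From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).
\bibitem{BZ} Y. Bi and J. Zhu, \emph{Curvature-free effects from volume growth and ends-counting and their applications}, arXiv:2605.12403.
\bibitem{Ca} M. Cai, \emph{Ends of Riemannian manifolds with nonnegative Ricci curvature outside a compact set}, Bull. Amer. Math. Soc. 24 (1991).
\bibitem{CG} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).
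\bibitem{DS} V. Datar and H. Seshadri, \emph{Volume comparison and rigidity for positive holomorphic sectional curvature}, arXiv:2608.15850.
\bibitem{De} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).
\bibitem{Gr} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).
\bibitem{GL} B. Guan and Q. Li, \emph{Complex Monge--Amp\`ere equations and totally real submanifolds}, Adv. Math. 225 (2010); arXiv:0910.1851.
\bibitem{Hi} N. Hitchin, \emph{On the curvature of rational surfaces}, Proc. Sympos. Pure Math. 27, Part 2, Amer. Math. Soc., 1975.
\bibitem{Ho} R. Hochard, \emph{Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.
\bibitem{KN} S. Ko{\l}odziej and N. C. Nguyen, \emph{Weak solutions to the complex Monge--Amp\`ere equation on Hermitian manifolds}, Contemp. Math. 644 (2015).
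\bibitem{LeT} M.-C. Lee and L.-F. Tam, \emph{Chern--Ricci flows on noncompact complex manifolds}, J. Differential Geom. 115 (2020).
\bibitem{Li} P. Li, \emph{On the structure of complete K\"ahler manifolds with nonnegative curvature near infinity}, Invent. Math. 99 (1990).
\bibitem{LT} P. Li and L.-F. Tam, \emph{Harmonic functions and the structure of complete manifolds}, J. Differential Geom. 35 (1992).
\bibitem{LW} P. Li and J. Wang, \emph{Comparison theorem for K\"ahler manifolds and positivity of spectrum}, J. Differential Geom. 69 (2005).
\bibitem{Liu} G. Liu, \emph{Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. 165 (2016). We quote the 2013 arXiv version, \emph{Three circle theorems on K\"ahler manifolds and applications}.
\bibitem{Ma} S. Matsumura, \emph{On projective manifolds with semi-positive holomorphic sectional curvature}, Amer. J. Math. 144 (2022).
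\bibitem{NR} T. Napier and M. Ramachandran, \emph{Structure theorems for complete K\"ahler manifolds}, Geom. Funct. Anal. 5 (1995).
\bibitem{SS} Z. Shen and C. Sormani, \emph{The codimension one homology of a complete manifold with nonnegative Ricci curvature}, Amer. J. Math. 123 (2001).
\bibitem{So} C. Sormani, \emph{On loops representing elements of the fundamental group of a complete manifold with nonnegative Ricci curvature}, Indiana Univ. Math. J. 50 (2001).
\bibitem{Ya} X. Yang, \emph{RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. 6 (2018).
\bibitem{Yau} S.-T. Yau, \emph{Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J. 25 (1976).
\bibitem{ZZ} S. Zhang and X. Zhang, \emph{On the structure of compact K\"ahler manifolds with nonnegative holomorphic sectional curvature}, arXiv preprint, 2023.
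\end{thebibliography}
\end{document}
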